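# ON THE POLES OF SHINTANI ZETA FUNCTIONS FOR GL(2)

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We continue the zeta function of the space of binary forms of degree $d\ge 4$ to the whole complex plane, prove a functional equation, and locate the poles. Infinitely many of them come from zeros of the Dedekind zeta function.

**Table of contents.**

Introduction
§1 Basic definitions
§2 Estimates of Eisenstein series
§3 Regularized integrals
§4 Contributions from unstable strata
§5 Non-vanishing of residues
§6 The main statement

## Introduction

Sato and Shintani [SS] attached to a prehomogeneous vector space a zeta function which counts generic orbits. For binary quadratic and cubic forms its poles were found by Shintani [Sh1], [Sh2], and adelically by Wright [W] and Yukie [Y1]. Binary forms of degree $d\ge4$ do not form a prehomogeneous vector space. Yukie [Y2] defined a zeta function $Z(\Phi,\omega,s)$ for them by summing over stable points. He continued it to $\mathrm{Re}(s)>\frac{d+1}2$ for odd $d$ and to $\mathrm{Re}(s)>\frac d2+2$ for even $d$, and left open the remaining poles and the deduction of density theorems. We know of no later enlargement of these half planes. By the geometry of numbers, Bhargava and Yang [BY] found the leading term in the count of classes of irreducible forms, and Shankar and Taniguchi [ST] found a second term for $d=4$.

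Our main result is Theorem (6.1). For every $d\geq4$, every number field $k$ and every $\omega$, the zeta function is meromorphic on $\mathbb C$, and an adjusted version of it satisfies a functional equation. The poles lie in an explicit finite set or at zeros of $L^S(hs,\omega_1^h)$, where $h=\lceil d/2\rceil$. Theorem (6.2) shows that infinitely many of these zeros do give poles, and that the Riemann hypothesis for $\zeta_k$ is equivalent to a statement about these poles. Theorem (6.3) continues the zeta function of the forms of any given factorization type. Corollary (6.4) deduces an asymptotic expansion for the smoothed number of classes of irreducible integral forms with coefficients of size $X$. Its leading term has order $X^{d+1}$ and its error is $O(X^{1+\epsilon})$.

We integrate over the scalars first, and use Gauss's lemma to write the sum over unstable forms as a product of Eisenstein series divided by an $L$-function. The integral over $\mathrm{GL}(2)$ is then regularized by Zagier's method [Z] (see also [JLR]). Truncated theta integrals for general representations were studied by Levy [L]. For $d=4,5$ our unstable term is essentially a specialization of Shintani's double zeta function [Sh2]. For $d=6,7$ it is closely related to the Eisenstein twists of the cubic zeta function studied by Hough and Lee [HL] and by Lee and Takloo-Bighash [LT], who also use Zagier's method. The divisor argument in §5 is of the kind used in Ekedahl's sieve [E].

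We do not decide whether every point in our list is a pole; for example, we do not examine the zeros with $\mathrm{Re}(s)\le0$. The density theorem is for smooth weights, so it does not contain the counts with sharp cutoff in [BY], [ST].

## §1 Basic definitions

We fix a number field $k$ and $d\ge4$, and put $h=\lceil d/2\rceil$, $m=d-h$. The notation is mostly that of [Y2]. For $\lambda>0$, $\underline\lambda$ is the idele with components $\lambda^{1/[k:\mathbb Q]}$ at the infinite places and $1$ elsewhere. The groups $\mathbb A/k$ and $\mathbb A^1/k^\times$ have volume $1$. At a finite place $v$, $\pi_v$ is a prime element and $q_v=|\pi_v|_v^{-1}$. Characters of $\mathbb A^\times/k^\times$ are unitary and trivial on the $\underline\lambda$. We put $\delta(\psi)=1$ if $\psi$ is trivial and $\delta(\psi)=0$ otherwise.

Let $V_n$ be the space of forms $x=\sum x_iv_1^{n-i}v_2^i=(x_0,\dots,x_n)$, and $V=V_d$. The group $G_2=\mathrm{GL}(2)$ acts by $(gx)(v)=x(vg)$, and $G=\mathrm{GL}(1)\times G_2$. Let $a(t_1,t_2)$ be the diagonal matrix and $n(u)=\left(\begin{smallmatrix}1&0\\u&1\end{smallmatrix}\right)$. These generate the Borel subgroup $B_2$. Let $K$ be the standard maximal compact subgroup of $G_{2\mathbb A}$, of volume $1$. On $G^0_{2\mathbb A}=\{g\mid|\det g|=1\}$ we use
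$$g=\kappa\,a(\underline\mu t_1,\underline\mu^{-1}t_2)n(u),\qquad dg=\mu^{-2}d\kappa\,d^\times\mu\,d^\times t_1d^\times t_2\,du,$$
with $\kappa\in K$ and $t_1,t_2\in\mathbb A^1$. We write $\mu=\mu(g)$. Then $\mu(g)=\|gv_2\|^{-1}$, where $\|\ \|$ is the product of the standard local norms. Let $\mathfrak X=G^0_{2\mathbb A}/G_{2k}$, and let $\mathfrak V_2$ be its volume.

For $T\ge1$ the set $\mathfrak X_T=\{g\mid \mu(g\gamma)\le T\text{ for all }\gamma\in G_{2k}\}$ is compact. Since $\|g\ell\|\|g\ell'\|\ge1$ for independent $\ell,\ell'\in V_{1k}$, its complement is $\{\mu(g)>T\}/B_{2k}$. There is a compact set $\Omega$ which covers $\mathfrak X_1$ and such that $g\in\Omega\,a(\underline\mu,\underline\mu^{-1})B_{2k}$ whenever $\mu=\mu(g)\ge1$.

The Fourier transform on $V_{n\mathbb A}$ is taken with respect to $[x,y]=\sum\binom ni^{-1}x_iy_{n-i}$. Let $\nu=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $g^\iota=\nu\,{}^tg^{-1}\nu$. Then $[gx,g^\iota y]=[x,y]$, and $\iota$ preserves $dg$ and $\mathfrak X_T$.

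The set $V_k^{\rm s}$ of $k$-stable points consists of the non-zero forms which are not divisible by the $h$-th power of a rational linear form. Let $\Phi\in\mathscr S(V_{\mathbb A})$, let $\omega=(\omega_1,\omega_2)$ be a pair of characters, and put $\chi_s=\omega_1|\ |^s$.

**Definition (1.1)** *For a $G_k$-invariant set $U\subset V_k^{\rm s}$, put*
$$F_U(g,s)=\omega_2(\det g)\int_{\mathbb A^\times/k^\times}\chi_s(t)\sum_{x\in U}\Phi(tgx)\,d^\times t,\qquad Z_U(\Phi,\omega,s)=\int_{\mathfrak X}F_U(g,s)\,dg.$$

For $U=V^{\rm s}_k$ this is the zeta function $Z(\Phi,\omega,s)$ of [Y2, (1.2)]. It is shown there that the integral converges absolutely for $\mathrm{Re}(s)\gg0$.

Let $S$ be a finite set of places, containing the infinite ones, outside which $\omega$ is unramified and $\Phi$ is *standard*, i.e. the characteristic function of the integral points. We write $L^S$ for partial $L$-functions, and put $M\Phi(x)=\int_K\omega_2(\det\kappa)\Phi(\kappa x)d\kappa$.

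## §2 Estimates of Eisenstein series

We often use the following bounds, valid for $\varphi\in\mathscr S(\mathbb A)$ and any $N\ge1$:
$$\sum_{x\in k^\times}|\varphi(\underline\lambda x)|\ll\lambda^{-N},\qquad\sum_{x\in k}|\varphi(\underline\lambda x)|\ll1+\lambda^{-1}.\tag{2.1}$$

For $\Psi\in\mathscr S(V_{n\mathbb A})$ and $\chi=\psi|\ |^s$, put
$$E_n(\Psi,g,\chi)=\int_{\mathbb A^\times/k^\times}\chi(t)\sum_{x\in V_{nk}\setminus\{0\}}\Psi(tgx)\,d^\times t .$$
This converges for $\mathrm{Re}(s)>n+1$. By Tate's argument it is meromorphic, its only poles are simple poles at $0$ and $n+1$ with residues $-\delta(\psi)\Psi(0)$ and $\delta(\psi)\widehat\Psi(0)$, and
$$E_n(\Psi,g,\chi)=E_n(\widehat\Psi,g^\iota,|\ |^{n+1}\chi^{-1}).\tag{2.2}$$

For $0\le i\le n$, put
$$C_{n,i}(\Psi,g,\chi)=\int_{\mathbb A^\times}\int_{\mathbb A^{n-i}}\chi(t)\Psi\big(tg(0,\dots,0,1,x_{i+1},\dots,x_n)\big)dx\,d^\times t.$$
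This is a Tate zeta function evaluated at $s-n+i$, so its only possible poles are $n-i$ and $n-i+1$. By a change of variables, replacing $g$ by $g\,a(\underline\mu t_1,\underline\mu^{-1}t_2)n(u)$ multiplies it by $\psi(t_1^{n-i}t_2^i)^{-1}\mu^{e_{n,i}(s)}$, where
$$e_{n,i}(s)=(2i-n)s+(n-i)(n-i+1).\tag{2.3}$$

**Proposition (2.4)** *The function $r_n=E_n-\sum_iC_{n,i}$ is entire in $s$. Fix $N$, a vertical strip, and the finite part of $\Psi$. Then for $\mu(g)\ge1$, $|r_n|$ is at most $\mu(g)^{-N}$ times a Schwartz norm of $\Psi_\infty$.*

*Proof.* Compact sets of translations can be absorbed into $\Psi$. So we may take $g=a(\underline\mu,\underline\mu^{-1})$ and $t=\underline\lambda$. Consider the $x$ whose first non-zero coordinate is $x_i$. Put $A=\lambda\mu^{n-2i}$ and $B_j=A^{-1}\mu^{2(j-i)}$. Poisson summation in $x_{i+1},\dots,x_n$ turns their sum into
$$\prod_{j>i}B_j\sum_{x_i\in k^\times}\sum_{y\in k^{n-i}}\Psi_i(\underline Ax_i,\underline B_{i+1}y_{i+1},\dots,\underline B_ny_n),$$
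where $\Psi_i$ is a partial Fourier transform. The term $y=0$ integrates to $C_{n,i}$. By (2.1), the other terms are
$$\ll\Big(\prod_{j>i}B_j\Big)A^{-N_1}(A^{-1}\mu^2)^{-N_2}(1+A)^n$$
for all $N_1,N_2\ge1$. Take $N_2$ large, with $N_1$ much larger than $N_2$ if $A\ge1$ and much smaller if $A\le1$. This gives $\mu^{-N}\min(A,A^{-1})^N$ for any $N$, and we integrate over $\lambda$. □

Now let $\Xi$ be a Schwartz–Bruhat function on $(V_{n_0}\oplus\dots\oplus V_{n_l})_{\mathbb A}$, and $\chi_j=\psi_j|\ |^{s_j}$. Let $\mathbb E(\Xi,g;s_0,\dots,s_l)$ be the result of applying the distribution $E_{n_j}(\cdot,g,\chi_j)$ in the $j$-th variable for each $j$. It is holomorphic unless some $s_j$ equals $0$ or $n_j+1$. The bounds in (2.4) are in terms of Schwartz norms, so they may be applied in one variable after another. This gives the following corollary.

**Corollary (2.5)** *For $\mu(g)\ge1$,*
$$\mathbb E=\sum_{i_0,\dots,i_l}(C_{n_0,i_0}\otimes\dots\otimes C_{n_l,i_l})(\Xi)+r.$$
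*After multiplication by a polynomial in the $s_j$, all terms are entire and $r\ll\mu(g)^{-N}$ for every $N$. The bound on $r$ is uniform when the $s_j$ lie in vertical strips, away from the integers.*

## §3 Regularized integrals

**Definition (3.1)** *A function $F(g,s)$ on $\mathfrak X\times\mathbb C$ is an admissible family if $F=\sum_eC_e+r$ on $\{\mu(g)\ge1\}/B_{2k}$, where $e$ runs through finitely many affine functions of $s$, and the following hold.*

(1) $C_e(g\,a(\underline\mu,\underline\mu^{-1})n(u),s)=\mu^{e(s)}C_e(g,s)$.

(2) *After multiplication by a non-zero entire function of $s$, the functions $F,C_e,r$ are continuous and entire in $s$, and $r\ll\mu(g)^{-N}$ for every $N$, locally uniformly in $s$.*

The $e$ with $C_e\ne0$ are the *exponents* of $F$. A point $s_0$ is *critical* for $e$ if $e(s_0)=2$ and $e\not\equiv2$. Admissible families form a vector space over the meromorphic functions. By (2.5), $\mathbb E$ is admissible along any complex line on which no $s_j$ is constant, and so is $\omega_2(\det g)\mathbb E$.

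Let $\overline C_e(s)$ be the integral of $C_e(\kappa a(t_1,t_2),s)$ over $K\times(\mathbb A^1/k^\times)^2$. Following [Z], we put
$$\int^*F=\int_{\mathfrak X_1}F\,dg+\int_{\{\mu(g)>1\}/B_{2k}}r\,dg+\sum_{e\not\equiv2}\frac{\overline C_e(s)}{2-e(s)}.\tag{3.2}$$
For generic $s$, as $T\to\infty$,
$$\int_{\mathfrak X_T}F\,dg=\int^*F+\sum_{e\not\equiv2}\frac{\overline C_e(s)T^{e(s)-2}}{e(s)-2}+\overline C_2(s)\log T+o(1).\tag{3.3}$$
So $\int^*F$ is meromorphic and linear in $F$, and it continues $\int_{\mathfrak X}F\,dg$ from any open set where that integral converges absolutely.

**Proposition (3.4)** *Suppose that $F$ is holomorphic at $s_0$.*

(1) *The function $\int^*F-\sum\overline C_e/(2-e)$ is holomorphic at $s_0$, the sum being over the exponents for which $s_0$ is critical.*

(2) *If there are no such exponents, the value of $\int^*F$ at $s_0$ is the constant term in the expansion of $\int_{\mathfrak X_T}F(g,s_0)dg$ in the functions $T^a(\log T)^b$.*

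*Proof.* Along a ray $g\,a(\underline\mu,\underline\mu^{-1})$, each polar Laurent coefficient of $\sum C_e$ at $s_0$ is a finite combination of functions $\mu^a(\log\mu)^b$. It is also a Laurent coefficient of $-r$, so it decreases rapidly. Hence it vanishes, separately for each $a$. Therefore $r$ is holomorphic at $s_0$, and by Cauchy's formula its bound holds near $s_0$. Also $\sum_{e(s_0)=a}\overline C_e\mu^{e}$ is holomorphic for each $a$.

Differentiating in $\mu$, we see that $\sum_{e(s_0)=a}\overline C_e(e-a)^b$ is holomorphic for every $b\ge0$. For $a\ne2$, expanding $1/(2-e)$ in powers of $e-a$ proves (1). The corresponding terms of (3.3) equal $T^{a-2}$ times a polynomial in $\log T$ at $s_0$, which proves (2). □

**Lemma (3.5)** *If $\chi=\psi|\ |^z$ and $\mathrm{Re}(z)>2$, the constant term of $\int_{\mathfrak X_T}\omega_2(\det g)E_1(\Psi,g,\chi)dg$ is $0$.*

*Proof.* Let $f=\omega_2(\det g)C_{1,1}$. The integrand is $E=\sum_{\gamma\in G_{2k}/B_{2k}}f(g\gamma)$. The integral of $f$ over $\{\mu(g)\le T\}/B_{2k}$ is a multiple of $T^{z-2}$. By unfolding, it equals $\int_{\mathfrak X_T}E+\int_{\mu(g)>T}(E-f)$. The last integral is $o(1)$, because $E-f\ll\mu^{2-\mathrm{Re}(z)}$. □

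## §4 Contributions from unstable strata

A *type* is a tuple $\tau=(n_0;(n_1,a_1),\dots,(n_l,a_l))$ of integers, with $n_0\ge0$, the others positive, and $n_0+\sum n_ja_j=d$. Put $a_0=1$. For $x\in V_k\setminus\{0\}$, let $N_\tau(x)$ be the number of points $([f_j])\in\prod_j\mathbb P(V_{n_j})(k)$ with $x\in k^\times\prod f_j^{a_j}$. Define $F_\tau$ as in (1.1), summing over all $x\neq0$ with the weights $N_\tau(x)$.

**Proposition (4.1)** *There is a Schwartz–Bruhat function $\Xi$ such that, with $\chi_j=\chi_s^{a_j}$,*
$$F_\tau(g,s)=\frac{\omega_2(\det g)\,\mathbb E(\Xi,g;s,a_1s,\dots,a_ls)}{\prod_{j\ge1}L^S(a_js,\omega_1^{a_j})}.$$

*Proof.* Factor $d^\times t$ so that the local units have volume $1$ outside $S$. For $v\in S$ and $j\ge1$, choose $\varphi_{jv}\in C_c^\infty(V_{n_j}(k_v)\setminus\{0\})$ with $\int\varphi_{jv}(tf)d^\times t=1$ for all $f\ne0$. Let $\Xi$ be standard outside $S$, and
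$$\Xi_S(f_0,\dots,f_l)=\Phi_S\Big(\prod_{j\ge0}f_j^{a_j}\Big)\prod_{j\ge1}\prod_{v\in S}\varphi_{jv}(f_j).$$
This is Schwartz–Bruhat, because the norm of $\prod_{j\geq1} f_j^{a_j}$ is bounded above and below on its support.

Let the $f_j$ be adelic forms which are non-zero at every place and primitive at almost all places. For $\mathrm{Re}(s)\gg0$,
$$\int\Xi(t_0f_0,\dots,t_lf_l)\prod_j\chi_s^{a_j}(t_j)d^\times t_j=\prod_{j\ge1}L^S(a_js,\omega_1^{a_j})\int_{\mathbb A^\times}\Phi\Big(t\prod_jf_j^{a_j}\Big)\chi_s(t)d^\times t.\tag{4.2}$$
At $S$ this follows from the substitution $t=\prod t_j^{a_j}$. Outside $S$ it is Gauss's lemma that a product of primitive forms is primitive. Now apply (4.2) to the $gf_j$, and sum over $\prod\mathbb P(V_{n_j})(k)$. □

So $F_\tau$ is admissible. We put $Z_\tau=\int^*F_\tau$. From (2.5), (3.2) and (3.4) we obtain the following.

**Corollary (4.3)** *The function $Z_\tau(s)\prod_{j\ge1}L^S(a_js,\omega_1^{a_j})$ is meromorphic on $\mathbb C$. Its poles lie in a finite set of rational numbers depending only on $\tau$. It is bounded in vertical strips for $|\mathrm{Im}(s)|\ge1$.*

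Let $\tau_0=(d;)$ and $\tau_1=(m;(1,h))$. For even $d$, let $\tau_2=(0;(1,h),(1,h))$ and $\tau_3=(0;(1,d))$. We put
$$Z_{\rm ad}(\Phi,\omega,s)=Z_{\tau_0},\qquad W(\Phi,\omega,s)=Z_{\tau_1}.$$
For even $d$, let $\alpha(u)=\|v_1+uv_2\|^{-1}$ and, for $\mathrm{Re}(s)\gg0$,
$$T_V(\Phi,\omega,s)=\delta(\omega_2\omega_1^{-h})\int_{\mathbb A^\times}\int_{\mathbb A}\chi_s(t)M\Phi\big(t(v_1+uv_2)^hv_2^h\big)\log\alpha(u)\,du\,d^\times t .$$
This is the distribution of [Y2, (3.14)]. For odd $d$ we put $T_V=0$.

**Proposition (4.4)** *We have $Z=Z_{\rm ad}-W-\frac12T_V$. If $d$ is even, $T_V=-Z_{\tau_2}$.*

*Proof.* Let $N=N_{\tau_1}(x)$. Then $x$ is $k$-stable if and only if $N=0$. If $d$ is odd, $N\le1$, and the characteristic function of $V^{\rm s}_k$ is $1-N$. If $d$ is even, $N\le2$, and it is $1-N+\binom N2$, where $\binom N2=\frac12(N_{\tau_2}-N_{\tau_3})$. By (3.5) and (4.1), $Z_{\tau_3}=0$. It remains to show that $\int^*(F_{\tau_2}-F_{\tau_3})=-T_V$ for $\mathrm{Re}(s)\gg0$.

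Let $f(g)=\omega_2(\det g)\int_{\mathbb A^\times}\chi_s(t)\Phi(tg(v_1v_2)^h)d^\times t$, and let $T_2$ be the diagonal torus. Then $F_{\tau_2}-F_{\tau_3}$ is the sum of $f(g\gamma)$ over $G_{2k}/T_{2k}$, that is, over ordered pairs of distinct lines in $V_{1k}$.

Integrate $f$ over the part of $G^0_{2\mathbb A}/T_{2k}$ where $\mu(g)\le T$ and $\mu(g\nu)\le T$. By unfolding, we get $\int_{\mathfrak X_T}(F_{\tau_2}-F_{\tau_3})$ plus the integral over $\mu(g)>T$ of the sum over pairs not containing $kv_2$. That sum is $O(\mu^{2(2-h\mathrm{Re}(s))})$, so its integral is $o(1)$.

On the other hand, for $g=\kappa\,n(u)a(\underline\mu t_1,\underline\mu^{-1}t_2)$ the measure is $d\kappa\,du\,d^\times\mu\,d^\times t_1d^\times t_2$, and $f$ is independent of $\mu$. The two conditions say that $\alpha(u)/T\le\mu\le T$. So the integral over $\mu$ gives $2\log T-\log\alpha(u)$, and the constant term is $-T_V$. □

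We now define
$$p_i=\frac{(d-i-1)(d-i+2)}{d-2i}\quad(0\le i\le d,\ 2i\ne d),\qquad p'_j=\frac{(m-j)(m-j+1)}{d-2j}\quad(0\le j<m).$$
The $p_i$ are the numbers of [Y2, §6]. We have $p_0=d+1-\frac2d$, $p_1=d+1$ and $p_{d-i}=d+1-p_i$, and $p_i$ is strictly increasing for $i<h$. The $p'_j$ are distinct, and $\frac23\le p'_j<m+1$.

The exponents of $\mathbb E$ for $\tau_1$ are among
$$hs+e_{m,j}(s)=e_{d,h+j}(s),\qquad e'_j(s)=2-hs+e_{m,j}(s)\qquad(0\le j\le m).$$
By (2.3),
$$2-e_{d,i}=(d-2i)(s-p_i),\qquad 2-e'_j=(d-2j)(s-p'_j),\qquad 2-e'_m=(h-m)s.\tag{4.5}$$
For even $d$, $e_{d,h}=h(h+1)$ is never $2$.

Let $\delta_i(\omega)=\delta(\omega_2\omega_1^{i-d})\delta(\omega_2\omega_1^{-i})$, and
$$\Sigma_i(\Phi,\omega,s)=\delta_i(\omega)C_{d,i}(M\Phi,1,\chi_s),$$
$$\Sigma'_j(\Phi,\omega,s)=\delta_j(\omega)\int\chi_s(t)M\Phi\big(t(v_1+uv_2)^hf\big)\,dx\,du\,d^\times t.$$
Here $f=(0,\dots,0,1,x_{j+1},\dots,x_m)\in V_{m\mathbb A}$, and the integral is over $\mathbb A^{m-j}\times\mathbb A\times\mathbb A^\times$.

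**Proposition (4.6)** *The exponents of $F_{\tau_0}-F_{\tau_1}$ are among the $e_{d,i}$ with $i<h$ and the $e'_j$. The corresponding functions $\overline C_e$ are $\Sigma_i$ and $-\Sigma'_j$. The function $L^S(hs,\omega_1^h)\Sigma'_j$ is holomorphic unless $hs=1,2$ or $s=m-j,\,m-j+1$.*

*Proof.* Apply (4.2) to $gv_2$ and $gf$, and integrate over $x$. This gives $(C_{1,1}\otimes C_{m,j})(\Xi)=L^S(hs,\omega_1^h)C_{d,h+j}(\Phi)$. So the exponents $e_{d,h+j}$ cancel. In the same way, using $g(v_1+uv_2)$ and integrating also over $u$, we see that the average of $\omega_2(\det g)(C_{1,0}\otimes C_{m,j})(\Xi)$ is $L^S(hs,\omega_1^h)\Sigma'_j$. □

## §5 Non-vanishing of residues

In this section $\omega$ is trivial. Let $\rho$ be a zero of $\zeta_k$ of multiplicity $n_\rho$, with $0<\beta=\mathrm{Re}(\rho)<1$.

Let $Y=V_1\oplus V_m$, with points $(\ell,f)$. By (4.5), the strip $0<\mathrm{Re}(s)<1/h$ contains no critical point for the $e_{d,i}$ or the $e'_j$. So $Z_{\rm ad}$ is holomorphic there, and so is $\int^*\mathbb E(\Xi,g;hs,s)$ for every $\Xi\in\mathscr S(Y_{\mathbb A})$. In particular $W$ has a pole of order at most $n_\rho$ at $\rho/h$.

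**Proposition (5.1)** *If $d$ is even and $\zeta_k(\rho/h)\ne0$, then for some $\Phi$, $Z$ has a pole of order $n_\rho+1$ at $\rho/h$.*

*Proof.* Let $J(x)=\sum(-1)^i\binom di^{-1}x_ix_{d-i}$ be the quadratic invariant. It does not vanish at $(v_1v_2)^h$. Let $\Phi$ be standard at the finite places. At an infinite place let $\Phi_v=\Phi_v^0|J|_v^{-\rho/2h}$, where $\Phi_v^0\ge0$ is $K_v$-invariant, compactly supported in $J\ne0$, and positive at $(v_1v_2)^h$.

Replace $\log\alpha(u)$ by $\alpha(u)^{s_1}$ in the definition of $T_V$. At a finite place the integral is a constant times
$$\zeta_v(s)\Big(1+(1-q_v^{-1})\sum_{n\ge1}q_v^{n(1-hs-s_1)}\Big)=\zeta_v(s)\frac{\zeta_v(hs+s_1-1)}{\zeta_v(hs+s_1)}.$$
At the infinite places $(t,u)$ stays in a compact set, so these places contribute an entire function $I(s,s_1)$. By the choice of $\Phi_v$, $I(\rho/h,0)\ne0$. Hence $T_V$ is a non-zero multiple of
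$$\frac{d}{ds_1}\Big|_{s_1=0}I(s,s_1)\,\zeta_k(s)\frac{\zeta_k(hs+s_1-1)}{\zeta_k(hs+s_1)}.$$
Since $\zeta_k(\rho-1)\ne0$, this has a pole of order $n_\rho+1$ at $\rho/h$. Now use (4.4). □

For the rest of this section $d$ is odd, so $h=m+1$. Let $R(\ell,f)=f(\ell_1,-\ell_0)$ be the resultant. We call $\Xi=\otimes_v\Xi_v\in\mathscr S(Y_{\mathbb A})$ *good* if $\Xi_v$ is compactly supported in $R\ne0$ for every infinite $v$.

**Lemma (5.2)** *Let $\Xi$ be good and standard outside $S$. There is a $\Phi$ such that $F_{\tau_1}=c(s)\mathbb E(\Xi,g;hs,s)/\zeta_k^S(hs)$, where $c(s)$ is the product of $(1-q_v^{-hs})(1-q_v^{-s})$ over the finite $v\in S$.*

*Proof.* For finite $v\in S$, replace $\Xi_v(\ell,f)$ by $\Xi_v(\ell,f)-\Xi_v(\pi_v^{-1}\ell,f)$, and then do the same in $f$. This multiplies $\mathbb E$ by $c(s)$, and makes $\Xi_v$ compactly supported in $\ell\ne0$, $f\ne0$.

On that set the map $(\ell,f)\mapsto\ell^hf\in V\setminus\{0\}$ is proper. Since $h>m$, its fibers are the orbits $(t\ell,t^{-h}f)$. Its differential is $\ell^{h-1}(h\dot\ell f+\ell\dot f)$, so it is an immersion modulo these orbits where $R\ne0$. Hence for each $v\in S$ there is $\Phi_v\in C_c^\infty(V(k_v))$ with $\Phi_v(\ell^hf)=\int\Xi_v(t\ell,t^{-h}f)d^\times t$. Take $\Phi$ standard outside $S$. Then (4.2) holds. □

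Let $P(\Xi;z,s)$ be the constant term of $\int_{\mathfrak X_T}\mathbb E(\Xi,g;z,s)dg$. By (3.4) and (5.2), $Z$ has a pole of order $n_\rho$ at $\rho/h$ for some $\Phi$ as soon as $P(\Xi;\rho,\rho/h)\ne0$ for some good $\Xi$. By (2.2),
$$P(\Xi;\rho,\rho/h)=P(\widehat\Xi;z',s'),\qquad z'=2-\rho,\quad s'=m+1-\rho/h.$$
We write $\xi=(\eta,y)$ for the dual variable. Let $G$ act on $Y$ by $(t,g)\xi=(g\eta,tgy)$, and put $\theta(t,g)=|t|^{s'}|\det g|^{(z'+ms')/2}$. Unfolding the three integrations in $P(\widehat\Xi;z',s')$ turns the sum over one $G_k$-orbit with finite stabilizer into a positive multiple of $\int_{G_{\mathbb A}}\widehat\Xi(\gamma\xi)\theta(\gamma)d\gamma$, when this converges absolutely.

Suppose first that $m\ge3$. We will isolate a single orbit. Fix a finite place $w$ and $\pi\in k$ which is a prime element at $w$. Put
$$y_*=v_1^m+\pi v_1v_2^{m-1}+\pi v_2^m,\qquad\xi_*=(v_2,y_*).$$
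The form $y_*$ is irreducible over $k_w$, and $\xi_*$ has trivial stabilizer.

Let $p=(\eta_1,-\eta_0)$ and $p'=(\partial_2y(p),-\partial_1y(p))$, and write $y(Xp+p')=\sum A_jX^{m-j}$. The $A_j$ are relative invariants of $G$, with $A_0=R$ and $A_1=0$. A rational point with $A_0\ne0$ can be moved to one with $\eta=v_2$, $y_0=1$, $y_1=0$, and then $A_j=(-m)^jy_j$. It follows that $G_k\xi_*$ is the set of rational points with $A_0A_m\ne0$ at which all the relative invariants in
$$\mathcal F=\{A_2,\dots,A_{m-2},\ A_{m-1}^m-\pi A_0A_m^{m-1}\}$$
vanish.

**Lemma (5.3)** *Let $m\ge3$. There is a good $\Xi$ such that $\int_{G_{\mathbb A}}\widehat\Xi(\gamma\xi_*)\theta(\gamma)d\gamma$ converges absolutely and is non-zero, and such that on the support of $\widehat\Xi_w$ we have $A_0A_m\ne0$ and $y$ has no root in $k_w$.*

*Proof.* Let $I_v$ be the local integral. For $g\in\mathrm{PGL}(2,k_v)$, normalize $\|g\|$ and $\|gx\|$ by the appropriate powers of $|\det g|_v$. If $x$ has degree $n$ and distinct roots, the Cartan decomposition gives $\|gx\|\gg\|g\|^{n-2}$, with constant $1$ for almost all $v$. Applying this to $v_2y_*$ and $y_*$, we get
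$$\|gv_2\|^{-\mathrm{Re}(z')}\|gy_*\|^{-\mathrm{Re}(s')}\ll\|g\|^{-a},\qquad a=\mathrm{Re}(z')+(m-2)\mathrm{Re}(s')>4.$$
The set $\|g\|\le X$ has volume $O(X^2)$. Integrating first over the center of $G_v$, we see that $I_v$ converges absolutely. For standard $\widehat\Xi_v$ and almost all $v$ it equals $\zeta_v(z')\zeta_v(s')(1+O(q_v^{1-a/2}))$. So the global integral converges absolutely, and it is enough to make $I_v\ne0$ for $v$ in a large finite set $S\ni w$.

For finite $v\in S$, let $\widehat\Xi_v$ be the characteristic function of a small compact open neighborhood of $\xi_*$.

For infinite $v$, we first find a point $\xi^*=(\ell,f)$ orthogonal to the tangent space $\mathfrak g\xi_*$, with $R(\xi^*)\ne0$. Let $L$ be the span of $y_*$, $v_1\partial_1y_*$, $v_2\partial_1y_*$. Then $\mathfrak g\xi_*$ is spanned by $(0,L)$, $(v_2,0)$ and $(v_1,v_1\partial_2y_*)$. Comparing coefficients shows that $v_2^m\notin L$. Since $y_*$ has finite stabilizer in $\mathrm{GL}(2)$, also $v_1\partial_2y_*\notin L$. So there is $f\perp L$ with $f_0=[f,v_2^m]\ne0$ and $c=[f,v_1\partial_2y_*]\ne0$. We take $\ell=-cv_2$.

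Let $\Xi_0\ge0$ be smooth, compactly supported in $R\ne0$, and positive at $\xi^*$. Put $\widehat\Xi_v(\xi)=\widehat\Xi_0(\xi-\lambda\xi_*)$ with $\lambda>0$. Then $\Xi_v$ has the same support as $\Xi_0$. Scalar multiplication on $Y$ is given by an element of $G_v$, so $I_v$ is a non-zero multiple of $\int\widehat\Xi_0(\lambda(\gamma\xi_*-\xi_*))\theta(\gamma)d\gamma$.

The orbit map is a homeomorphism onto its image. So the complement of any neighborhood of $1$ contributes $O(\lambda^{-N})$ as $\lambda\to\infty$. Therefore $|\lambda|_v^5$ times the integral tends to a positive multiple of
$$\int_{\mathfrak g\xi_*}\widehat\Xi_0=\mathrm{const}\cdot\int_{(\mathfrak g\xi_*)^\perp}\Xi_0>0.$$
We take $\lambda$ large. □

**Proposition (5.4)** *If $d\ge7$ is odd and $\beta<\frac h{h+1}$, then for some $\Phi$, $Z$ has a pole of order $n_\rho$ at $\rho/h$.*

*Proof.* Let $\Xi$ be as in (5.3), and let $Q$ be large. For a prime $\mathfrak p$ with $Q<N\mathfrak p\le2Q$, let $\widehat\Xi^{\mathfrak p}$ be $\widehat\Xi$ times the characteristic function of the set where $A(\xi_{\mathfrak p})\equiv0\bmod\mathfrak p$ for all $A\in\mathcal F$. Then $\Xi^{\mathfrak p}$ is good. Its component at $\mathfrak p$ is bounded by $1$ and supported in $\mathfrak p^{-1}$ times the integral points. We show that the average of $P(\widehat\Xi^{\mathfrak p};z',s')$ over $\mathfrak p$ has a non-zero limit as $Q\to\infty$.

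Let $g\in\Omega\,a(\underline\mu,\underline\mu^{-1})$ with $\mu\ge1$. For $t,t'\in\mathbb A^\times$, put $\lambda_1=|t|\mu$, $\lambda_2=|t'|\mu^m$ and
$$\Theta_{\mathfrak p}=\sum_{\xi\in Y_k}\widehat\Xi^{\mathfrak p}(tg\eta,t'gy).$$
By the condition at $w$, only terms with $\eta\ne0$ and $y_0\ne0$ occur. Let $\Theta^+$ be the sum over such $\xi$, formed with $|\widehat\Xi(\xi)|\log(2+\|\xi\|_\infty)$ in place of $\widehat\Xi^{\mathfrak p}(\xi)$. By (2.1), for every $N$,
$$\Theta_{\mathfrak p}\ll\Theta^+\ll|t|^{-2}|t'|^{-m-1}(1+\lambda_1)(1+|t|/\mu)^{-N}(1+\lambda_2)^{-N}.\tag{5.5}$$
Since $\Xi^{\mathfrak p}$ vanishes when $\ell=0$ or $f=0$, Poisson summation and (2.1) also give
$$\Theta_{\mathfrak p}\ll|t|^{-2}|t'|^{-m-1}(Q\lambda_1)^{N_1}(Q\lambda_2)^{N_2}\qquad(N_1\ge2,\ N_2\ge m+1).\tag{5.6}$$
So $\iint|t|^{z'}|t'|^{s'}\Theta_{\mathfrak p}\,d^\times t\,d^\times t'$ converges for all values of the parameters, and equals $\mathbb E(\widehat\Xi^{\mathfrak p},g;z',s')$.

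Fix a small $\epsilon>0$. Let $\mathcal R$ be the region $\lambda_1,\lambda_2\ge Q^{-1}(Q\mu)^{-\epsilon}$. By the geometric mean of (5.5) and (5.6), the complement of $\mathcal R$ contributes $O((Q\mu)^{-N})$ for every $N$. By (5.5),
$$\iint_{\mathcal R}|t|^{\mathrm{Re}(z')}|t'|^{\mathrm{Re}(s')}\Theta^+\ll(Q\mu)^{2\epsilon}\cdot Q^\beta\mu^{2-\beta}\cdot(Q\mu^m)^{\beta/h}=(Q\mu)^{2\epsilon}Q^{\beta+\beta/h}\mu^{2-\beta/h}.\tag{5.7}$$
This is integrable against $\mu^{-2}d^\times\mu$. So $P(\widehat\Xi^{\mathfrak p};z',s')$ is the ordinary integral of $\mathbb E$ over $\mathfrak X$.

For $\xi\in G_k\xi_*$ the condition at $\mathfrak p$ always holds. By dominated convergence, the contribution of these $\xi$ from $\mathcal R$ tends to a positive multiple of the integral in (5.3).

For any other $\xi$ which occurs, $A(\xi)\ne0$ for some $A\in\mathcal F$. Let $\xi'=(tg\eta,t'gy)$. Then $A(\xi')$ is an idele of norm $|t|^a|t'|^b$, where $(a,b)$ is the bidegree of $A$. On the support of $\widehat\Xi$ its finite part is bounded, and integral outside $S$. So in $\mathcal R$ the number of $\mathfrak p$ which divide it is $O(\log(Q\mu)+\log(2+\|\xi'\|_\infty))$. There are $\gg Q/\log Q$ primes in all. By (5.7), these $\xi$ contribute $O(Q^{-1+\beta+\beta/h+4\epsilon})$ to the average, and this tends to $0$. □

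When $m=2$, $G$ has an open orbit in $Y$, and we need a different argument. We use the large sieve of Goldmakher and Louvel [GL, Theorem 1.1 and §2], with the matrix transposed. It gives an ideal $\mathfrak c$ and quadratic Hecke characters $\chi_{\mathfrak a}$, of conductor $\mathfrak a$ times a divisor of $\mathfrak c$, such that
$$\sum_{N\mathfrak a\le X}\Big|\sum_{N\mathfrak b\le X}c_{\mathfrak b}\chi_{\mathfrak a}(\mathfrak b)\Big|^2\ll X^{1+\epsilon}\sum|c_{\mathfrak b}|^2.$$
Here $\mathfrak a,\mathfrak b$ are squarefree and prime to $\mathfrak c$. Let $S$ contain the divisors of $2\mathfrak c$. Every quadratic character is some $\chi_{\mathfrak a}$ times one of finitely many characters.

Let $\mathrm{Re}(\sigma)>\frac12$, and let $\chi\ne1$ have conductor of norm $\ll X$. Shifting the contour by $\frac12$ and using the convexity bound gives
$$L^S(\sigma,\chi)=\sum_{\mathfrak n}\chi(\mathfrak n)N\mathfrak n^{-\sigma}e^{-N\mathfrak n/X}+O(1),$$
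with $\mathfrak n$ prime to $S$. Write $\mathfrak n$ as a squarefree ideal times a square, and apply Cauchy's inequality and the large sieve. We obtain, locally uniformly in $\sigma$,
$$\sum_{\chi^2=1,\ \chi\ne1,\ N(\mathrm{cond}\,\chi)\le X}|L^S(\sigma,\chi)|\ll X^{1+\epsilon}.\tag{5.8}$$

**Proposition (5.9)** *If $d=5$ and $\zeta_k(\rho/2)\ne0$, then for some $\Phi$, $Z$ has a pole of order $n_\rho$ at $\rho/3$.*

*Proof.* Let $D$ be the discriminant of $y$. For the moment let $z',s'$ vary, and write $z'=2\sigma_1$, $s'=\sigma_1+2\sigma_2$. The point of interest is $(\sigma_1,\sigma_2)=(1-\frac\rho2,1+\frac\rho{12})$. We take $\widehat\Xi$ standard outside $S$, and supported in $RD\ne0$ at some finite place.

The $G_k$-orbits in $RD\ne0$ correspond to the quadratic étale algebras $k'$, and have stabilizers of order $2$. For large $\mathrm{Re}(\sigma_1),\mathrm{Re}(\sigma_2)$, unfolding and the product formula give
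$$P(\widehat\Xi;z',s')=c\sum_{k'}\prod_vJ_v(k'),\qquad J_v(k')=\int_{G_v}\big(\widehat\Xi_v|R|_v^{\sigma_1}|D|_v^{\sigma_2}\big)(\gamma\xi_{k'})\,d\gamma,\tag{5.10}$$
with $c>0$. Up to a constant, $J_v(k')$ is the integral of $\widehat\Xi_v|R|_v^{\sigma_1-1}|D|_v^{\sigma_2-1}$ over the open orbit in $Y(k_v)$ determined by $k'\otimes k_v$. It is holomorphic in the domain $\mathrm{Re}(\sigma_1)>\frac12$, $\mathrm{Re}(\sigma_2)>1$.

For $v\notin S$ we compute as in [Sh2]. Let $\Delta$, of valuation $0$ or $1$, represent $k'\otimes k_v$. Moving $\eta$ to a multiple of $v_2$, and counting integral $y$ modulo integral triangular matrices, we find
$$J_v(k')=\zeta_v(2\sigma_1)\sum_{i,n\ge0}q_v^{-i\sigma_1}|\pi_v^{2n}\Delta|_v^{\sigma_2}\,\#\{b\bmod\pi_v^i\mid b^2\equiv\pi_v^{2n}\Delta\}.$$
The terms with $n=0$ give $\zeta_{k',v}(\sigma_1)|\Delta|_v^{\sigma_2}$. The number of $b$ is always at most $2q_v^{i/2}$. So $J_v(k')=\zeta_{k',v}(\sigma_1)|\Delta|_v^{\sigma_2}(1+O(q_v^{-2}))$, locally uniformly in the above domain.

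Continue each Euler product by means of $\zeta^S_{k'}(\sigma_1)$. By (5.8), the series (5.10) then converges absolutely and locally uniformly in that domain, for $\sigma_1\ne1$. No exponent of $\mathbb E$ equals $2$ at the point of interest. Applying (3.4) along the line through it in the direction $(1,1)$, we see that (5.10) holds at that point, which we now fix.

We next make the term $k'=k\times k$ non-zero. Since $\zeta_k(1-\frac\rho2)\ne0$, it suffices to take $S$ large and to arrange $J_v(k\times k)\ne0$ for $v\in S$. At finite places this is clear.

Suppose that it is impossible at an infinite place, with $\Xi_v$ compactly supported in $R\ne0$. Let $\mathcal D$ be $|R|_v^{\sigma_1-1}|D|_v^{\sigma_2-1}$ on the split orbit and $0$ elsewhere. Then the Fourier transform of $\mathcal D$ is supported on $R=0$. So $\mathcal D$ is annihilated by a power of the operator dual to $R$, namely
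$$\square=\partial_{y_0}\partial_{\eta_1}^2-2\partial_{y_1}\partial_{\eta_0}\partial_{\eta_1}+\partial_{y_2}\partial_{\eta_0}^2.$$
Direct differentiation gives $\square(R^aD^b)=2a^2(2a+2b+1)R^{a-1}D^b$. For $a=-\frac\rho2-n$ and $b=\frac\rho{12}$, with $n\ge0$ an integer, the coefficient is never zero. This is a contradiction.

Finally, let $S'$ be a finite set of places outside $S$. For $v\in S'$, replace $\widehat\Xi_v$ by a function supported in the split orbit and with the same value of $J_v(k\times k)$. This deletes from (5.10) the $k'$ which are non-split at some place of $S'$, and leaves the other terms unchanged. As $S'$ grows, the sum tends to the term $k'=k\times k$. So it is non-zero for some good $\Xi$. □

**Proposition (5.11)** *If $d$ is odd and $p'_j\ne2/h$, then $\Sigma'_j(\Phi,1,p'_j)\ne0$ for some $\Phi$.*

*Proof.* Put $s=p'_j$. Then $hs>2$, and $s-m+j$ is negative and not an integer. Use (5.2) with $\Xi$ standard at all finite places. These places contribute $\zeta_k(hs-1)\zeta_k(s-m+j)/\zeta_k(hs)\ne0$. An infinite place contributes the $K_v$-average of the regularized integral
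$$\iint\Xi_v(\ell,v_2^jf')\,|\ell_0|_v^{hs-2}|f'_0|_v^{s-m+j-1}\,d\ell\,df'.$$
If $j\ge1$, take $\Xi_v\ge0$ concentrated near a point $(v_1,v_2^jf')$ at which $v_1v_2f'$ has distinct roots. No nearby form has a root of multiplicity $j+1$. So $f_0'\ne0$ on the support, and the average is positive.

If $j=0$, fix $\ell\neq0$ and regard the average as a distribution in $f$. Its Fourier transform is a non-zero multiple of a positive measure whose support is the cone of multiples of $m$-th powers. This cone is not invariant under translation along any line. So the distribution is not supported on the hyperplane $R(\ell,f)=0$, and some $\Xi_v$ supported in $R\ne0$ gives a non-zero value. □

## §6 The main statement

**Theorem (6.1)** *Let $d\ge4$, and let $k,\omega,\Phi$ be arbitrary.*

(1) *The function $Z(\Phi,\omega,s)$ is meromorphic on $\mathbb C$.*

(2) *The function $Z_{\rm ad}=Z+W+\frac12T_V$ has at most simple poles, at $0$, $d+1$ and the $p_i$, and no others. It satisfies*
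$$Z_{\rm ad}(\Phi,\omega,s)=Z_{\rm ad}(\widehat\Phi,\omega^{-1},d+1-s).$$

(3) *Every pole of $Z(\Phi,\omega,s)$ is a zero of $L^S(hs,\omega_1^h)$ or one of the points*
$$p_i\ (0\le i<h),\qquad p'_j\ (0\le j<m),\qquad \tfrac2h,\qquad0,\qquad\tfrac1h\ (d\text{ even}).$$
*The product of $Z$ with $L^S(hs,\omega_1^h)$ for odd $d$, or with its square for even $d$, has only finitely many poles.*

(4) *In the half plane $\mathrm{Re}(s)>\frac1h$, the function*
$$Z(\Phi,\omega,s)-\frac{\delta(\omega_1)\delta(\omega_2)\mathfrak V_2\widehat\Phi(0)}{s-(d+1)}-\sum_{0\le i<h}\frac{\Sigma_i(\Phi,\omega,p_i)}{(d-2i)(s-p_i)}+\sum_{p'_j\ne1,\,2/h}\frac{\Sigma'_j(\Phi,\omega,p'_j)}{(d-2j)(s-p'_j)}$$
*is holomorphic, except possibly at $\frac2h$ and, for even $d$, at $1$.*

*Proof.* Statement (1) and the last assertion of (3) follow from (4.3) and (4.4).

The functional equation follows from (2.2) and (3.3), because $\iota$ preserves $\mathfrak X_T$. The polar parts of $F_{\tau_0}$ at $0$ and $d+1$ are multiples of $\omega_2(\det g)$, which is admissible with exponent $0$. Subtract them and apply (3.4) and (4.5). Since $p_i\ne d-i,\,d-i+1$, the function $\Sigma_i$ is holomorphic at $p_i$. This proves (2).

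Let $F=F_{\tau_0}-F_{\tau_1}$. By (4.1), $F$ is holomorphic except at $0$, $d+1$, $m+1$, $\frac2h$ and the zeros of $L^S(hs,\omega_1^h)$. By (4.5) and (4.6), its critical points are among the $p_i$ with $i<h$, the $p'_j$ and $0$.

At $s=m+1$, $F$ has at most a simple pole. The residue has the form $\omega_2(\det g)E_1(\Psi,g,\chi_{m+1}^h)$, and $m+1$ is not critical. Applying (3.4)(2) and (3.5) to $(s-m-1)F$, we see that $\int^*F$ is holomorphic at $m+1$. By (3.4)(1), $\int^*F=Z_{\rm ad}-W$ has poles only as stated in (3). Its principal parts at the $p_i$, and at the $p'_j\ne1,\frac2h$, are those in (4), since $\Sigma'_j$ is holomorphic at such a $p'_j$ by (4.6).

For even $d$ it remains to consider $T_V=-Z_{\tau_2}$. The family $F_{\tau_2}$ is holomorphic except at $0$, $1=p'_{m-1}$, $\frac2h$ and the zeros of $L^S(hs,\omega_1^h)$. Its exponents are among $2hs$, $2$ and $4-2hs$, so its only possible critical point is $\frac1h$. This proves (3) and (4). □

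For odd $d$ and trivial $\omega$, (5.11) shows that every $p'_j\ne\frac2h$ is a pole for some $\Phi$. The next theorem concerns the zeros.

**Theorem (6.2)** *Let $d\ge4$, and let $\omega$ be trivial.*

(1) *Let $\rho$ be a zero of $\zeta_k$ with $0<\mathrm{Re}(\rho)\le\frac12$ and $\zeta_k(\rho/2)\zeta_k(\rho/h)\ne0$. For some $\Phi$, depending on $\rho$, $Z(\Phi,1,s)$ has a pole at $\rho/h$. Its order is $n_\rho$ if $d$ is odd and $n_\rho+1$ if $d$ is even. There are infinitely many such $\rho$.*

(2) *The Riemann hypothesis holds for $\zeta_k$ if and only if, for every $\Phi$, all poles of $Z(\Phi,1,s)$ in the strip $0<\mathrm{Re}(s)<\frac1h$ lie on the line $\mathrm{Re}(s)=\frac1{2h}$.*

*Proof.* The poles are given by (5.1), (5.4) and (5.9). Start with any of the infinitely many zeros with $0<\mathrm{Re}(\rho)\le\frac12$, and divide by $2$ or $h$ as long as the result is a zero. This process stops, because the zeros do not accumulate at $0$. It stops at a zero as in (1). Since the real parts are bounded, only finitely many zeros lead to a given one. This proves (1).

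If the Riemann hypothesis fails, we can start with $\mathrm{Re}(\rho)<\frac12$, and we obtain a pole off the line. The converse follows from (6.1)(3). □

The *factorization type* of a form is the multiset of pairs (degree, multiplicity) of its distinct irreducible factors over $k$.

**Theorem (6.3)** *Let $U\subset V_k^{\rm s}$ consist of all forms whose factorization type lies in a given set.*

(1) *The function $Z_U(\Phi,\omega,s)$ is meromorphic on $\mathbb C$. Its poles lie in a finite set of rational numbers depending only on $d$, or at zeros of the $L^S(as,\omega_1^a)$ with $1\le a\le d$.*

(2) *If $U$ is the set of irreducible forms, the only poles with $\mathrm{Re}(s)>d-1$ are at most simple poles at $d+1$ and $d+1-\frac2d$. The residues are $\delta(\omega_1)\delta(\omega_2)\mathfrak V_2\widehat\Phi(0)$ and $\frac1d\Sigma_0(\Phi,\omega,p_0)$.*

*Proof.* Regard factorization types as types with $n_0=0$. The number $N_\tau(x)$ depends only on the factorization type $\tau'$ of $x$, and is positive if $\tau'=\tau$. If it is non-zero and $\tau'\ne\tau$, then either $\tau'$ has a larger value of $\sum a_j$, or it has the same value and fewer pairs. So the matrix $(N_\tau(\tau'))$ is triangular and invertible. Hence $F_U$ is a linear combination of the $F_\tau$, and (1) follows from (4.3).

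In (2), the type $\{(d,1)\}$ has coefficient $1$. An irreducible form has $x_0\ne0$. So for large real $s$, the proof of (2.4) gives $F_U\ll\mu^{d(d+1-s)}$. Therefore every exponent of $F_U$ has slope at most $-d$. By (2.3) it is then of the form $-ds+\sum n_j(n_j+1)$. The type $\{(d,1)\}$ gives the critical point $p_0$. All other types give critical points which are at most $d-1$.

In $\mathrm{Re}(s)>d-1$ the family $F_U$ has at most two poles. The one at $d+1$ comes from $\{(d,1)\}$. The one at $d$ comes from $\{(d-1,1),(1,1)\}$, and its residue has the form $\omega_2(\det g)E_1(\Psi,g,\chi_d)$. By (3.4) and (3.5), it gives no pole of $Z_U$. □

Now let $k=\mathbb Q$ and $G^1=\{g\in\mathrm{GL}(2,\mathbb R)\mid\det g=\pm1\}$. Let $\varphi$ be a smooth $G^1$-invariant function on the real forms of non-zero discriminant, with compact support modulo $G^1$. Put
$$N_\varphi(X)=\sum_x\frac{\varphi(x/X)}{\#\mathrm{Stab}_{\mathrm{GL}(2,\mathbb Z)}(x)},$$
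where $x$ runs through the $\mathrm{GL}(2,\mathbb Z)$-classes of integral forms of degree $d$ which are irreducible over $\mathbb Q$.

**Corollary (6.4)** *Suppose that $\zeta(s)\ne0$ for $\mathrm{Re}(s)>\vartheta$, where $\frac12\le\vartheta\le1$. (The value $\vartheta=1$ is always allowed.) Then*
$$N_\varphi(X)=c_0X^{d+1}+c_1X^{d+1-2/d}+\sum_pX^pQ_p(\log X)+O(X^{\vartheta+\epsilon}).$$
*Here $p$ runs through a finite set of rational numbers $\le d-1$ depending only on $d$, and the $Q_p$ are polynomials. If $\varphi\ge0$ is not identically zero, then $c_0>0>c_1$.*

*Proof.* The group $G^1$ acts properly on the forms of non-zero discriminant. So $\varphi(x)=\int_{G^1}\Phi_\infty(gx)dg$ for some $\Phi_\infty\in C_c^\infty$, which can be taken non-negative if $\varphi$ is. Let $\Phi$ be standard at the finite places, and let $U$ be the set of irreducible forms. By unfolding, $Z_U(\Phi,1,s)$ is a positive multiple of $\int_0^\infty N_\varphi(X)X^{-s}d^\times X$.

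The functions $1/\zeta(as)$ grow at most polynomially in $\mathrm{Re}(s)\ge\vartheta+\epsilon$. By (4.3), so does $Z_U$ in vertical strips, with an exponent independent of $\Phi$. Multiplying $Z_U$ by $s$ amounts to applying a radial derivative to $\Phi_\infty$. So $Z_U$ in fact decreases rapidly. We apply Mellin inversion, move the contour, and use (6.3).

Finally, $c_1$ is a positive multiple of $\zeta(1-\frac2d)\int|x_0|^{-2/d}M\Phi_\infty(x)dx$, and $\zeta(1-\frac2d)<0$. □

For $d=4$, in terms of the height $H=X^6$ of [ST], the two leading terms have orders $H^{5/6}$ and $H^{3/4}$. The further terms are $O(H^{1/2+\epsilon})$, and the error is $O(H^{1/6+\epsilon})$.

We end with the possible poles of $Z(\Phi,\omega,s)$ in $\mathrm{Re}(s)>\frac1h$ for small $d$. In each case, those after the semicolon lie outside the half plane of [Y2].

(1) For $d=4$: $5,\ \frac92$; $\ \frac32,\ 1$.

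(2) For $d=5$: $10,\ 6,\ \frac{28}5$; $\ \frac65,\ \frac23$.

(3) For $d=6$: $9,\ 7,\ \frac{20}3$; $\ 2,\ \frac32,\ 1,\ \frac23$.

(4) For $d=7$: $18,\ \frac{28}3,\ 8,\ \frac{54}7$; $\ \frac{12}7,\ \frac65,\ \frac23,\ \frac12$.
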